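\documentclass[a4paper,11pt,reqno]{amsart}

\usepackage{amsmath,amssymb,amsthm,mathrsfs,mathtools}
\usepackage{a4wide}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\e}{\varepsilon}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\Hone}{\mathcal{H}^1}
\newcommand{\per}{\mathcal{P}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\Fun}{\mathscr{F}}
\newcommand{\M}{\mathfrak{M}}
\newcommand{\K}{\mathfrak{K}}
\newcommand{\St}{\mathfrak{S}}
\newcommand{\dis}[2]{\mathrm{d}(#1,#2)}
\newcommand{\defeq}{\coloneqq}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\title{The double bubble theorem in normed planes}
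\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The shortest way to enclose and separate two given areas in the plane is known when length is measured with the Euclidean norm, or with one of two particular polygonal norms. We treat an arbitrary norm, and we allow the wall between the two chambers to carry any weight $\lambda\in(0,2)$. We prove that every minimizer is a standard double bubble: three arcs join two points, the outer ones lie on Wulff shapes, and the inner one lies on a Wulff shape or is a shortest path. As an application we show that the least perimeter is a concave function of the two areas.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

The double bubble problem asks for the least perimeter needed to enclose and separate two prescribed volumes. In the Euclidean plane it was solved by Foisy, Alfaro, Brock, Hodges, and Zimba \cite{Foi93}: the minimizer consists of three circular arcs meeting at two points. The corresponding theorem in $\R^3$ is due to Hutchings, Morgan, Ritor\'e, and Ros \cite{HMRR02}, and in $\R^n$ to Reichardt \cite{Rei08}. Lawlor \cite{Law14} allowed unequal surface tensions. For more chambers we refer to Milman and Neeman \cite{MN25} and to the recent preprints \cite{Wan26,LWXZ26} on Sullivan's conjecture. A central difficulty in these problems is that a chamber may have several components. The known ways around it depend on reflections, rotations, or conformal maps.

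These symmetries are lost when the cost of an interface depends on its direction, as it does for crystals. For one chamber the minimizer is the Wulff shape \cite{Bus47,FM91}. Planar clusters for a general norm were introduced by Morgan, French, and Greenleaf \cite{MFG98}, who proved existence and regularity results and determined the double bubbles for the $\ell^1$ norm. Wecht, Barber, and Tice \cite{WBT00} considered the same norm with a weight on the common wall. Duncan, O'Dwyer, and Procaccia gave another proof for $\ell^1$ \cite{DOP23} and treated the hexagonal norm \cite{DOP24}, and Friedrich, G\'orny, and Stefanelli studied $\ell^1$ in three dimensions \cite{FGS24}. For general anisotropies there are results on the local structure of minimizers \cite{FPS23}, on partitions with a single bounded chamber \cite{Ben26}, and on periodic double tilings \cite{NNP26}. As far as we know, the double bubble problem itself has remained open for all other norms, apart from linear images of those just listed. In particular, the chambers were not known to be connected.

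Our main result (Theorem~\ref{thm:main}) covers every norm, all areas, and every weight $\lambda\in(0,2)$ on the wall. It states that each minimizer has connected chambers and is bounded by three arcs. The two outer arcs lie on Wulff shapes, and the wall lies on a Wulff shape or is a shortest path. The least perimeter is therefore given by a minimization over three real parameters. No smoothness or strict convexity is assumed.

The proof has the two-step structure used by Bonacini, Cristoferi, and Topaloglu \cite{BCT25} for the stability of the lens partition, which goes back to the \emph{selection principle} of Cicalese and Leonardi \cite{CL12}. In the first step a penalized problem turns a hypothetical counterexample into a sequence of regular ones. Here the penalization acts on the areas, and the regularity comes from smoothing the norm. The selected clusters are only local minimizers, as in \cite{KS89}, and this is what lets us reach \emph{all} the minimizers of a crystalline norm. In the second step the regular counterexamples are excluded by a second-order computation. We show that an equilibrium without empty chambers has at least as many negative directions as it has bounded components (Theorem~\ref{thm:index}). Each component is completed to a Wulff shape, and the second variation then splits into terms which can be made negative one at a time.

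Replacing the area constraints by inequalities is a classical device for planar clusters, see \cite{Foi93,Wic04}. The idea of bounding the number of components through the second variation comes from \cite{HMRR02} and from Morgan and Wichiramala \cite{MW02}. We do not claim uniqueness of the minimizer, which fails already for $\ell^1$. We also leave open the case of different weights on the two outer interfaces.

\medskip
The plan is the following. Section~\ref{sec:main} fixes the notation and states Theorem~\ref{thm:main}. The two steps of the proof occupy Sections~\ref{sec:selection} and~\ref{sec:index}. In Section~\ref{sec:application} we deduce that the least perimeter is concave. The Appendix collects what we need about shortest arcs with given endpoints and area.

\section{Definitions and main result}\label{sec:main}

\subsection{Anisotropic clusters: definitions}

We write $u\wedge v\defeq u_1v_2-u_2v_1$, and $|\cdot|$ denotes both the Euclidean norm and the area. Let $\|\cdot\|$ be a norm on $\R^2$, and set
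\[
W\defeq\{\xi\in\R^2 : \xi\wedge v\leq\|v\|\text{ for all }v\},\qquad\text{so that}\qquad \|v\|=\max_{\xi\in W}\xi\wedge v .
\]
The set $W$ is a convex body and $W=-W$. A \emph{Wulff shape of radius $r>0$} is a set $z+rW$.

Curves are Lipschitz maps on compact intervals. The length and the signed area of a curve $\gamma$ starting at $q$ are
\[
L(\gamma)\defeq\int\|\gamma'\|,\qquad a(\gamma)\defeq\frac12\int(\gamma-q)\wedge\gamma' .
\]
For a set of finite perimeter (see \cite{Mag12}) we put $P(E)\defeq\int_{\partial^*E}\|\nu_E^\perp\|\dd\Hone$. The Wulff inequality \cite{FM91} states that, if $0<|E|<\infty$,
\begin{equation}\label{eq:wulff}
P(E)\geq2\sqrt{|W||E|},
\end{equation}
with equality exactly for Wulff shapes. If $\gamma$ is closed, $a(\gamma)$ is the integral of its winding number. Applying \eqref{eq:wulff} to the level sets of the winding number gives
\begin{equation}\label{eq:wulff-curves}
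L(\gamma)\geq2\sqrt{|W||a(\gamma)|}.
\end{equation}
When $a(\gamma)>0$, equality holds only if $\gamma$ goes once counterclockwise around a Wulff shape.

We call a norm \emph{elliptic} if its unit circle is smooth and has positive curvature. Every norm is a limit of elliptic ones, uniformly on bounded sets. For an elliptic norm and $v\neq0$ there is a unique $\xi(v)\in\partial W$ with $\xi(v)\wedge v=\|v\|$, and the differential of the norm at $v$ is $\xi(v)\wedge\cdot$\,. The map $\xi$ is an odd diffeomorphism from the Euclidean unit circle onto $\partial W$. With $n(\theta)\defeq(\cos\theta,\sin\theta)$ and $\tau(\theta)\defeq(-\sin\theta,\cos\theta)$ we have
\begin{equation}\label{eq:elliptic}
\frac{\mathrm d}{\mathrm d\theta}\,\xi(\tau(\theta))=\psi(\theta)\tau(\theta),
\qquad
\|v\|-\xi(v_0)\wedge v\geq c|v-v_0|^2\quad\text{for }|v|=|v_0|=1,
\end{equation}
for a smooth function $\psi>0$ and a constant $c>0$. Moreover $W$ is strictly convex, so the boundaries of two distinct Wulff shapes have at most two common points.

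\begin{definition}[Cluster]
A \emph{cluster} is a partition $\E=(\E(0),\E(1),\E(2))$ of $\R^2$ into sets of finite perimeter, considered up to null sets, such that $A(\E)\defeq(|\E(1)|,|\E(2)|)$ is finite. The points of $\E(i)$ are said to have \emph{label} $i$.
\end{definition}

Fix $\lambda\in(0,2)$. The interfaces between the labels $0,1$ and between the labels $0,2$ have weight $\sigma=1$, and the one between $1,2$ has weight $\sigma=\lambda$. These three weights satisfy the strict triangle inequalities. The \emph{perimeter} of $\E$ is the weighted length of its interfaces, that is,
\begin{equation}\label{eq:perimeter}
\per(\E)\defeq\Bigl(1-\frac\lambda2\Bigr)P(\E(0))+\frac\lambda2P(\E(1))+\frac\lambda2P(\E(2)).
\end{equation}
Convergence of clusters refers to the distance $\dis{\E}{\G}\defeq\frac12\sum_i|\E(i)\triangle\G(i)|$, for which each term of \eqref{eq:perimeter} is lower semicontinuous. For $m=(m_1,m_2)\in(0,\infty)^2$ the double bubble problem is
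\begin{equation}\label{eq:problem}
I(m)\defeq\inf\{\per(\E) : A(\E)=m\}.
\end{equation}
When the union $\partial\E$ of the interfaces is a finite graph, the components of its complement are called \emph{faces}. An \emph{empty chamber} is a bounded face with label $0$.

\subsection{Main result: minimizers are standard}

A \emph{Wulff arc} is a simple arc with distinct endpoints on the boundary of a Wulff shape. It is \emph{positive} if it runs counterclockwise, and \emph{negative} otherwise. A curve from $q_0$ to $q_1$ is a \emph{geodesic} if its length is $\|q_1-q_0\|$. For a strictly convex norm the only geodesics are segments.

\begin{definition}[Standard double bubble]\label{def:standard}
A cluster $\E$ is a \emph{theta cluster} if $\partial\E$ consists of three simple curves $\gamma_1,\gamma_0,\gamma_2$ from $q_0$ to $q_1\neq q_0$, disjoint except for their endpoints, and $\gamma_1-\gamma_0$ and $\gamma_0-\gamma_2$ are the counterclockwise boundaries of $\E(1)$ and $\E(2)$. It is a \emph{standard double bubble} if, in addition, $\gamma_1$ is a positive Wulff arc, $\gamma_2$ is a negative Wulff arc, and $\gamma_0$ is a Wulff arc or a geodesic.
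\end{definition}

For $v\neq0$ and $a\in\R$, let $\ell(v,a)$ be the least length of a curve from $0$ to $v$ with signed area $a$. The optimal curves are described in Lemma~\ref{lem:dido}. The following theorem is proved at the end of Section~\ref{sec:index}.

\begin{theorem}[Double bubble theorem in normed planes]\label{thm:main}
Let $\|\cdot\|$ be any norm on $\R^2$, let $\lambda\in(0,2)$, and let $m_1,m_2>0$. Then \eqref{eq:problem} has a minimizer, every minimizer is a standard double bubble, and
\begin{equation}\label{eq:formula}
I(m)=\min_{v\neq0,\ a\in\R}\bigl\{\ell(v,a+m_1)+\lambda\,\ell(v,a)+\ell(v,a-m_2)\bigr\}.
\end{equation}
\end{theorem}

For an elliptic norm the minimizers also satisfy the equilibrium conditions \eqref{eq:equilibrium} below. In particular, the radii of their arcs obey $\lambda/r_0=|1/r_1-1/r_2|$.

\section{Selection principle and regularity}\label{sec:selection}

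In this section we reduce the study of minimizers to that of stable equilibria for elliptic norms. The norm $\|\cdot\|$ and the areas $m$ are fixed.

\subsection{Selection principle}

Set
\[
J=J(m)\defeq\inf\{\per(\E) : |\E(1)|\geq m_1,\ |\E(2)|\geq m_2\},
\]
\[
\Lambda\defeq\frac{3J}{\min\{m_1,m_2\}},\qquad
\beta\defeq\frac12\min\{\lambda,2-\lambda\},\qquad
a_0\defeq\frac{\beta^2|W|}{4\Lambda^2},
\]
and consider the penalized functional
\[
\Fun(\E)\defeq\per(\E)+\Lambda\sum_{i=1}^2\bigl(m_i-|\E(i)|\bigr)_+ .
\]
Let $s\defeq\max_i(1-|\E(i)|/m_i)_+$. By scaling $\per(\E)\geq\sqrt{1-s}\,J\geq(1-s)J$, and so $\Fun(\E)\geq(1+2s)J$. Hence $\inf\Fun=J$, and $\Fun$ has the same minimizers as the problem defining $J$. We denote the set of these minimizers by $\M$.

A norm $\|\cdot\|'$ is \emph{admissible} if $\frac12\|\cdot\|\leq\|\cdot\|'\leq2\|\cdot\|$. We write $P'$, $\per'$, $\Fun'$ for the corresponding functionals, keeping $\Lambda$ and $a_0$ unchanged. A cluster is \emph{reduced} if its boundary is a finite union of segments and all its faces have area at least $a_0$.

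\begin{lemma}\label{lem:reduction}
Let $\|\cdot\|'$ be admissible.
\begin{enumerate}
\item If $\partial\E$ is a finite graph and $C$ is a bounded face, then $C$ can be given the label of an adjacent face so that $\per'$ decreases by at least $\beta P'(C)\geq\beta\sqrt{|W||C|}$.
\item For every cluster $\E$ there are reduced clusters $\G_j$ with
\[
\limsup_{j\to\infty}\bigl(\Fun'(\G_j)+\Lambda\,\dis{\G_j}{\E}\bigr)\leq\Fun'(\E).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $L_i$ be the length of the part of $\partial C$ adjacent to the label $i$, and let $G_i$ be the decrease of perimeter when $C$ receives this label. If $C$ has label $0$, then
\[
G_1=L_1+(1-\lambda)L_2,\qquad G_2=L_2+(1-\lambda)L_1,\qquad G_1+G_2=(2-\lambda)P'(C).
\]
If $C$ has label $1$ (the label $2$ is symmetric), then
\begin{equation}\label{eq:gains}
G_0=L_0+(\lambda-1)L_2,\qquad G_2=\lambda L_2,\qquad \lambda G_0+(2-\lambda)G_2=\lambda P'(C).
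\end{equation}
In both cases the larger gain is at least $\beta P'(C)$. If only one label is adjacent to $C$, it is the one with the larger gain. The last inequality in (1) follows from \eqref{eq:wulff}.

(2) Partitions of finite perimeter can be approximated in $L^1$ by polyhedral ones, with convergence of every interfacial energy with continuous density \cite{BCG17}. After a truncation, we may therefore assume that $\partial\E$ is a finite union of segments. If a face $C$ has $|C|<a_0$, we apply (1). The perimeter drops by at least $2\Lambda|C|$, the penalty grows by at most $\Lambda|C|$, and the number of faces decreases. Finitely many such steps lead to a reduced $\G$ with $\Fun'(\G)+\Lambda\dis{\G}{\E}\leq\Fun'(\E)$.
\end{proof}

The least perimeter of two disjoint or nested Wulff shapes bounding the areas $m$ is
\[
J_0(m)\defeq2\sqrt{|W|}\,\min\bigl\{\sqrt{m_1}+\sqrt{m_2},\ \sqrt{m_1+m_2}+\lambda\sqrt{m_1},\ \sqrt{m_1+m_2}+\lambda\sqrt{m_2}\bigr\}.
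\]
Suppose that $\partial\E$ is a finite graph with exactly two bounded faces, labelled $1$ and $2$. Every edge separates two different faces. So either $\E$ is a theta cluster, or $\partial\E$ consists of two Jordan curves with at most one common point. By \eqref{eq:wulff},
\begin{equation}\label{eq:two-faces}
\text{either $\E$ is a theta cluster, or}\quad\per(\E)\geq J_0(A(\E)).
\end{equation}

\begin{lemma}\label{lem:compactness}
We have $J<J_0(m)$. Moreover, there are $\eta,R>0$ such that $\operatorname{diam}\partial\G\leq R$ for every reduced $\G$ with $\Fun(\G)\leq J+\eta$. Consequently, every sequence with $\Fun(\E_k)\to J$ converges to an element of $\M$, up to translations and subsequences.
\end{lemma}

\begin{proof}
\emph{Step 1: a minimizer does not consist of two separate pieces.} Let $\E^1,\E^2$ be clusters for which the sets $U^j\defeq\E^j(1)\cup\E^j(2)$ are bounded and have positive area. Suppose that placing them far apart gives a minimizer. The area of $K\defeq U^1\cap U^2$ is a continuous function of their relative translation, with compact support, and it is not identically zero. We may thus choose the translation so that $0<|K|<a_0$ and the interfaces of the two clusters meet in an $\Hone$-null set.

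Let $L^1$ be the length of $\partial^*U^1$ inside $U^2$, and $L^2$ that of $\partial^*U^2$ inside $U^1$, so that $L^1+L^2=P(K)$. Superimpose the clusters, using on $K$ the labels of $\E^1$. Compared with $\per(\E^1)+\per(\E^2)$, this saves at least $L^2-(\lambda-1)_+L^1$. Using the labels of $\E^2$ saves at least $L^1-(\lambda-1)_+L^2$. One of the two savings is at least $\beta P(K)\geq2\Lambda|K|$, while the penalty grows by at most $\Lambda|K|$. This contradicts minimality.

\smallskip\noindent\emph{Step 2: $J<J_0(m)$.} By Step 1, two disjoint Wulff shapes do not minimize. Consider nested Wulff shapes $B_1\subset B$, with label $1$ on $B_1$ and label $2$ on $B\setminus B_1$. Translate $B_1$ so that $K\defeq B_1\setminus B$ has area in $(0,a_0)$ and the two boundaries meet in a null set. Let $L_0$ and $L_2$ be the lengths of $\partial B\cap B_1$ and $\partial B_1\setminus B$. Giving $K$ the label $1$ or the label $0$ saves, respectively, the amounts $G_0$ or $G_2$ in \eqref{eq:gains}. One of them is at least $\beta P(K)$, and we conclude as before.

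\smallskip\noindent\emph{Step 3: compactness.} Suppose that $\G_k$ are reduced, $\Fun(\G_k)\to J$, and $\operatorname{diam}\partial\G_k\to\infty$. By \eqref{eq:wulff} and the perimeter bound, the bounded faces are bounded in number and in diameter. Along a subsequence, the faces with nonzero label split into at least two groups of bounded diameter, whose mutual distances diverge. After translation each group converges to a bounded cluster of positive area. These limits, placed far apart, form a minimizer, against Step 1. This gives $\eta$ and $R$.

Finally, if $\Fun(\E_k)\to J$, Lemma~\ref{lem:reduction} provides reduced $\G_k$ with $\Fun(\G_k)\to J$ and $\dis{\G_k}{\E_k}\to0$. The last claim follows from compactness in $BV$.
\end{proof}

\begin{definition}\label{def:selected}
A cluster $\E$ with positive areas is a \emph{selected minimizer} for an admissible norm $\|\cdot\|'$ if:
\begin{enumerate}
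\item there is $\e>0$ such that $\Fun'(\E)\leq\Fun'(\G)$ whenever $\dis{\G}{\E}\leq\e$, and such that $\Fun'(\E)<\inf\Fun'+\beta\sqrt{|W|\e}$;
\item $\E$ is the limit of reduced clusters $\G_j$ with uniformly bounded boundaries and with $\per'(\G_j)\to\per'(\E)$.
\end{enumerate}
\end{definition}

By the two lemmas, every element of $\M$ is a selected minimizer for $\|\cdot\|$ itself.

\begin{theorem}[Selection principle]\label{thm:selection}
Let $\K\subset\M$ be nonempty, translation invariant, and both open and closed in $\M$. Then there are elliptic norms $\|\cdot\|_k\to\|\cdot\|$, selected minimizers $\E_k$ for $\|\cdot\|_k$, and $\E\in\K$, such that $\E_k\to\E$ and $\per(\E_k)\to\per(\E)$.
\end{theorem}

\begin{proof}
By Lemma~\ref{lem:compactness} there is $\e>0$ such that every element of $\M$ at distance at most $3\e$ from $\K$ belongs to $\K$. Take admissible elliptic norms converging to $\|\cdot\|$, with functionals $\Fun_k$, and set
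\[
J_k\defeq\inf\Fun_k,\qquad \mu_k\defeq\inf\{\Fun_k(\G) : \dis{\G}{\K}\leq2\e\}.
\]
Since $\Fun_k/\Fun\to1$ uniformly, both $J_k$ and $\mu_k$ tend to $J$. Applying Lemma~\ref{lem:reduction} to a minimizing sequence for $\mu_k$, we find reduced clusters $\G_{k,j}$ with
\[
\limsup_{j\to\infty}\Bigl(\Fun_k(\G_{k,j})+\Lambda\bigl(\dis{\G_{k,j}}{\K}-2\e\bigr)_+\Bigr)\leq\mu_k .
\]
For $k$ large, and then $j$ large, we have $\Fun(\G_{k,j})\leq J+\eta$. By Lemma~\ref{lem:compactness} we may translate the boundaries of these clusters into a fixed disc. Along a subsequence $\G_{k,j}\to\E_k$ as $j\to\infty$, and
\begin{equation}\label{eq:selection}
\Fun_k(\E_k)\leq\lim_{j\to\infty}\Fun_k(\G_{k,j})\leq\mu_k,\qquad
\dis{\E_k}{\K}\leq2\e+\frac{\mu_k-J_k}{\Lambda}.
\end{equation}
A subsequence of $(\E_k)$ converges to some $\E\in\M$, with $\per(\E_k)\to\per(\E)$. By the choice of $\e$ we have $\E\in\K$. Thus $\dis{\E_k}{\K}\leq\e$ for large $k$, and so $\Fun_k\geq\mu_k$ on the ball of radius $\e$ about $\E_k$. The first two inequalities in \eqref{eq:selection} are then equalities. Since $\mu_k-J_k\to0$, all the conditions of Definition~\ref{def:selected} hold for large $k$.
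\end{proof}

\subsection{Regularity of selected minimizers}

In this subsection the norm is elliptic, and we drop the primes.

\begin{definition}[Equilibrium]\label{def:equilibrium}
A cluster $\E$ with positive areas is an \emph{equilibrium} if the following hold. The set $\partial\E$ is a finite graph whose edges are smooth arcs or smooth closed curves. At each vertex three edges meet, and the three sectors have angles in $(0,\pi)$ and carry the three labels. There are \emph{pressures} $p_0=0$ and $p_1,p_2\geq0$ such that
\begin{equation}\label{eq:equilibrium}
\sigma_e\,\xi(\gamma')-\kappa_e\gamma\ \text{ is constant on each edge $e$},\qquad
\sum_{j=1}^3\sigma_j\,\xi(v_j)=0\ \text{ at each vertex}.
\end{equation}
Here $\gamma$ parametrizes $e$, the number $\kappa_e$ is the pressure on its left minus the pressure on its right, and $v_j$ are the outgoing tangents at the vertex.
\end{definition}

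An edge with $\kappa_e=0$ is a segment. An edge with $\kappa_e>0$ runs counterclockwise on a Wulff shape of radius $\sigma_e/\kappa_e$. For a Lipschitz vector field $X$, let $\E_{tX}$ be the image of $\E$ under $\mathrm{Id}+tX$, and let $\delta A(X)\in\R^2$ be the derivative of $A(\E_{tX})$ at $t=0$. Write $p=(p_1,p_2)$. By \eqref{eq:elliptic} and \eqref{eq:equilibrium},
\begin{equation}\label{eq:expansion}
\per(\E_{tX})-p\cdot A(\E_{tX})=\per(\E)-p\cdot A(\E)+\tfrac12t^2Q(X)+o(t^2),
\end{equation}
where, in terms of Euclidean arclength,
\begin{equation}\label{eq:Q}
Q(X)\defeq\sum_eQ_e(X),\qquad Q_e(X)\defeq\int_e\Bigl(\sigma_e\psi\,(\gamma'\wedge X')^2-\kappa_e\,X\wedge X'\Bigr)\dd s .
\end{equation}
The equilibrium is \emph{stable} if $Q(X)\geq0$ whenever $\delta A(X)=0$. Since the edges meet transversally, every continuous field on $\partial\E$ that is Lipschitz on the edges extends to a Lipschitz field on $\R^2$.

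Regularity theorems for global minimizers are proved in \cite{MFG98,FPS23}. We need local minimizers and weights, so we give a direct proof. It treats interfaces as chains with coefficients in a finite group, an idea used by White \cite{Whi96}.

A \emph{net} is a finite family of curves, each of type $01$, $02$ or $12$, with the following property. For $i=1,2$, the curves of types $0i$ and $12$ have altogether an even number of ends at every point. They can then be joined into closed curves, and we let $V_i$ be the set where the total winding number is odd. The cluster of the net is given by $\E(1)=V_1\setminus V_2$ and $\E(2)=V_2\setminus V_1$. It satisfies
\begin{equation}\label{eq:net}
\per(\E)\leq\sum_\gamma\sigma_\gamma L(\gamma),
\end{equation}
and the inequality is strict if a set of positive length is traversed more than once. Indeed, up to an $\Hone$-null set, $\partial^*V_i$ consists of the points traversed an odd number of times by the types $0i$ and $12$. At a point traversed by a single type, $\E$ has no interface or an interface with the weight of that type. At a point traversed by two types, the sum of their weights exceeds every weight.

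Uniform limits of nets with a bounded number of curves and bounded length are again nets, and the sets $V_i$ converge. Also, changing a net inside a disc changes its cluster only in that disc.

\begin{theorem}\label{thm:regularity}
A selected minimizer for an elliptic norm is a stable equilibrium without empty chambers.
\end{theorem}

\begin{proof}
\emph{Step 1: a net of $C^1$ curves.} The clusters $\G_j$ of Definition~\ref{def:selected} have a bounded number of faces. By Euler's formula their boundaries are nets with a bounded number of curves. A subsequence converges to a net with cluster $\E$, with $|V_1\cap V_2|=0$, and with equality in \eqref{eq:net}. We discard constant curves and parametrize the others by Euclidean arclength. By local minimality and \eqref{eq:net},
\begin{equation}\label{eq:almost}
\text{no change of the net in a disc of small radius $s$ saves more than $\Lambda\pi s^2$.}
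\end{equation}
Replace a subarc of small Euclidean length $s$ by its chord, whose direction we call $v_0$. From \eqref{eq:elliptic} and \eqref{eq:almost} we get $\int|\gamma'-v_0|^2\leq Cs^2$ on that subarc. By Campanato's criterion each curve is $C^{1,1/2}$ up to its ends.

\smallskip\noindent\emph{Step 2: junctions.} Finitely many half-curves leave a given point $x$ of the net. Let $v_j$ be their unit tangents, $\sigma_j$ their weights, and $\xi_j\defeq\xi(v_j)$.

If two half-curves have the same type, we can replace their initial pieces of length $s$ by a single chord. Letting $s\to0$ in \eqref{eq:almost} gives $\|v_1\|+\|v_2\|\leq\|v_1-v_2\|$, that is, $v_2=-v_1$. So each type occurs at most twice.

If two half-curves have different types, we can replace their initial pieces by segments starting from $x+stw$, and join $x$ to $x+stw$ by a segment of the third type. Let $\sigma_3$ be the weight of that type. Letting $s\to0$ and then $t\downarrow0$ gives
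\begin{equation}\label{eq:merge}
(\sigma_1\xi_1+\sigma_2\xi_2)\wedge w\leq\sigma_3\|w\|\qquad\text{for all }w\in\R^2.
\end{equation}
In particular $v_1\neq v_2$, since $\sigma_1+\sigma_2>\sigma_3$.

The numbers of half-curves of the three types have the same parity. Up to order, they are $(1,1,1)$, $(2,0,0)$, $(2,2,0)$ or $(2,2,2)$. In the third case two curves of different types cross transversally. One of the four sectors then lies in $V_1\cap V_2$, which is impossible. In the fourth case there are three distinct tangent lines. Let $v_2$ be a tangent of maximal weight, and let $v_1,v_3$ be its neighbours, which have the other two types. Then $\xi_2$ is a positive combination of $\xi_1$ and $\xi_3$, so we may assume $\xi_1\wedge v_2>0$. This contradicts \eqref{eq:merge} with $w=v_2$.

The case $(1,1,1)$ occurs only at ends of curves. Therefore $\partial\E$ is a finite $C^1$ graph, and each vertex has three edges with distinct directions and different types.

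\smallskip\noindent\emph{Step 3: first and second variation.} The map $\delta A$ is onto $\R^2$, as one sees by bending single edges. Since $\E$ locally minimizes $\per$ with its own areas, there are Lagrange multipliers $p_1,p_2$ for which the first variation of $\per-p\cdot A$ vanishes. An edge contributes $\int_e(\sigma_e\xi\wedge X'-\kappa_eX\wedge\gamma')$ to this variation. This gives \eqref{eq:equilibrium}, and hence the smoothness of the edges. Increasing an area does not increase the penalty, so $p_i\geq0$.

At a vertex no two of the $\xi_j$ are parallel, by \eqref{eq:equilibrium} and the strict triangle inequalities. So the $\xi_j$ lie in no closed half-plane bounded by a line through the origin. The same is true of the $v_j$, because $\xi$ is an odd homeomorphism. Thus the three angles are less than $\pi$.

If $\delta A(X)=0$, a correction of order $t^2$ to the field $tX$ restores the areas, and local minimality gives $Q(X)\geq0$.

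Finally, let $C$ be an empty chamber. By Lemma~\ref{lem:reduction}(1), relabelling it lowers the perimeter without raising the penalty. The second inequality of Definition~\ref{def:selected}(1) forces $|C|<\e$, and this contradicts the first.
\end{proof}

\section{Instability of non-standard equilibria}\label{sec:index}

We now carry out the second step of the strategy.

\begin{theorem}\label{thm:index}
Let the norm be elliptic, and let $\E$ be an equilibrium without empty chambers and with $N$ bounded faces. Then $Q$ is negative definite on an $N$-dimensional space of fields. In particular, if $\E$ is stable then $N=2$.
\end{theorem}

We first compute $Q$ on an arc $e$ of weight $1$ that runs counterclockwise on a Wulff shape of radius $1/\kappa$. Parametrize $e$ by the angle $\theta\in[\theta_0,\theta_1]$ for which its tangent is $\tau(\theta)$. We call $\theta_1-\theta_0$ the \emph{turning} of $e$.

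\begin{lemma}\label{lem:arc}
If $X=fn+h\tau$ on $e$, then
\begin{equation}\label{eq:Q-arc}
Q_e(X)=\kappa\int_{\theta_0}^{\theta_1}(f_\theta^2-f^2)\dd\theta-\kappa\,[fh]_{\theta_0}^{\theta_1}.
\end{equation}
Suppose moreover that $f=y\cdot n$, where $y(\theta)=X(\theta_0)+\int_{[\theta_0,\theta]}\tau\dd\mu$ for a finite measure $\mu\geq0$, and that $y(\theta_1)=X(\theta_1)$. Then
\begin{equation}\label{eq:Q-path}
Q_e(X)=-\kappa\int_{[\theta_0,\theta_1]}f\dd\mu .
\end{equation}
\end{lemma}

\begin{proof}
We have $\psi\dd\theta=\kappa\dd s$ and $X_\theta=(f_\theta-h)n+(f+h_\theta)\tau$. So the integrand in \eqref{eq:Q} equals
\[
\kappa\bigl((f_\theta-h)^2-f(f+h_\theta)+h(f_\theta-h)\bigr)\dd\theta=\kappa\bigl(f_\theta^2-f^2-(fh)_\theta\bigr)\dd\theta .
\]
For the second claim, $f_\theta=y\cdot\tau$ and $\mathrm d(y\cdot\tau)=\mathrm d\mu-f\dd\theta$. Hence $\mathrm d(f\,y\cdot\tau)=(f_\theta^2-f^2)\dd\theta+f\dd\mu$, and we integrate this identity.
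\end{proof}

One should think of $y$ as a convex path with the same tangent directions as $e$. The atoms of $\mu$ are its straight sides, and $y$ is constant on the intervals of directions that correspond to its corners. If $e$ has turning less than $\pi$, the tangent lines at its ends meet at a point, which we call the \emph{apex} of $e$.

\begin{proof}[Proof of Theorem~\ref{thm:index}]
The form $Q$ and the number of bounded faces are additive over the connected components of $\partial\E$. So we consider one component $\Gamma$. If $\Gamma$ has no vertices, it bounds a Wulff shape $B$, and the field $X(x)=x$ gives $Q(X)=-2|\kappa||B|<0$. Assume then that $\Gamma$ has vertices. From now on ``face'' means a bounded face of $\Gamma$, with the label and the pressure found along its boundary.

\smallskip\noindent\emph{Step 1: a Wulff shape for each face.} Each edge separates different labels. Thus $\Gamma$ is a cubic graph without bridges, and all components of its complement are bounded by Jordan curves. Every vertex touches the label $0$, and there are no empty chambers. So every vertex lies on the outer Jordan curve, whose edges we call \emph{outer}. The other edges, the \emph{walls}, are disjoint cross-cuts of its interior. Hence the faces form a tree, in which two faces are joined when they share a wall. Outer edges and walls alternate along the boundary of a face.

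The constant $c_e\defeq\sigma_e\xi-\kappa_e\gamma$ changes sign when $e$ is reversed. By \eqref{eq:equilibrium}, its values on the three edges leaving a vertex add up to zero. Since $\Gamma$ is planar, there are vectors $c_C$ attached to the faces, and the zero vector attached to the exterior, such that $c_e$ is the vector on the left of $e$ minus the one on the right. (For Euclidean foams compare \cite{Mou97}.) Orient $\partial C$ counterclockwise. Then
\begin{equation}\label{eq:centre}
\xi(\gamma')=p_C\,\gamma+c_C\qquad\text{on all outer edges of }C .
\end{equation}

We claim that $p_C>0$. Otherwise all outer edges of $C$ are segments with one and the same direction, and the tangent does not turn counterclockwise along any wall of $C$. From one outer edge to the next, the tangent turns by two angles less than $\pi$ and by a nonpositive amount. The total is a multiple of $2\pi$, so it is nonpositive. This is impossible, since the tangent to $\partial C$ turns by $2\pi$ in all.

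By \eqref{eq:centre}, the outer edges of $C$ run counterclockwise on a single Wulff shape $B_C$ of radius $1/p_C$. For each wall $\omega$ of $C$, let the \emph{gap} $g_{C,\omega}$ be the positive arc of $\partial B_C$ with the same initial and final points as $\omega\subset\partial C$. The outer edges and the gaps of $C$ form a smooth closed curve $S_C$ running on $\partial B_C$.

\smallskip\noindent\emph{Step 2: the size of the gaps.} Let $\omega$ be a wall between faces $C$ and $D$ with $p_C\leq p_D$. The three angles at an end of $\omega$ are less than $\pi$. So the prolongation of the outer edge of $C$ points strictly into the sector of $D$, and hence into the interior of $B_D$. The curves $\partial B_C$ and $\partial B_D$ are thus distinct, and they meet only at the ends of $\omega$. It follows that $g_{C,\omega}\subset B_D$.

The radius of $B_D$ is at most that of $B_C$, and $W$ is strictly convex and symmetric. So $B_D$ cannot contain two opposite points of $\partial B_C$. We conclude that
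\begin{equation}\label{eq:small-gap}
\text{if $p_C\leq p_D$, then $g_{C,\omega}$ has turning less than $\pi$.}
\end{equation}

Call a gap \emph{large} if its turning is at least $\pi$. Each wall has at most one large gap. A face $D$ with a large gap has the higher of the two pressures, and is therefore convex. The turning of $\partial D$ across a wall, including the two corners, then lies in $(0,2\pi)$ and equals the turning of the gap. So $S_D$ goes exactly once around $B_D$.

\smallskip\noindent\emph{Step 3: splitting of $Q$.} Attach all the gaps to $\Gamma$ at their ends, ignoring any other intersections. For a Lipschitz field on this enlarged graph,
\begin{equation}\label{eq:splitting}
Q=\sum_CQ_{S_C}+\sum_\omega R_\omega,\qquad R_\omega\defeq Q_\omega-Q_{g_{C,\omega}}-Q_{g_{D,\omega}},
\end{equation}
where $C,D$ are the faces adjacent to $\omega$, and the gaps of a face are assigned weight $1$ and $\kappa$ equal to its pressure.

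By \eqref{eq:Q-arc}, the form $Q_{S_C}$ depends only on the normal component $f$. Its kernel contains every field with $f=z\cdot n$ for a constant vector $z$.

The kernel of $R_\omega$ contains every field that is constant on $\omega$ and its two gaps. To see this, orient $\omega$ from $q_0$ to $q_1$ with $D$ on its left. Then $g_{D,\omega}$ goes from $q_0$ to $q_1$, and $g_{C,\omega}$ goes from $q_1$ to $q_0$. By \eqref{eq:Q},
\[
R_\omega(X+z)-R_\omega(X)=-\bigl((p_D-p_C)-p_D+p_C\bigr)\,z\wedge\bigl(X(q_1)-X(q_0)\bigr)=0 .
\]

Assign to each face $D$ the term $Q_{S_D}$. If $D$ has a large gap $g_{D,\omega}$, assign to it $R_\omega$ as well. No term is assigned twice. We shall construct a field $X_D$ with $Q(X_D)<0$ which lies in the kernel of every term not assigned to $D$. By \eqref{eq:splitting} these fields are pairwise $Q$-orthogonal, so $Q$ is negative definite on their span, and their restrictions to $\Gamma$ are independent.

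The \emph{branch} of $D$ at a wall $\omega$ consists of $\omega$, its two gaps, and the edges and gaps of all faces on the other side of $\omega$. Different branches of $D$ are disjoint.

\smallskip\noindent\emph{Step 4: faces without a large gap.} Place the origin at the centre of $B_D$. On the branch at each wall $\omega$, let $X_D$ be the constant $z_\omega$, where $z_\omega$ is the apex of $g_{D,\omega}$. On the outer edges of $D$ let the normal component be $x\cdot n$. At the ends of $\omega$ this agrees with $z_\omega\cdot n$, so we can choose the tangential component to make $X_D$ continuous.

This field lies in the kernel of all terms except $Q_{S_D}$. On $S_D$ its normal component is $y\cdot n$, where $y$ is the closed path obtained from $S_D$ by replacing each gap with the two tangent segments through its apex. All the tangent lines of this path touch $B_D$, so $f>0$ on the support of the corresponding measure $\mu$. As $Q_{S_D}$ does not depend on the tangential component, \eqref{eq:Q-path} gives $Q(X_D)=Q_{S_D}(X_D)<0$.

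\smallskip\noindent\emph{Step 5: faces with a large gap.} Let $g_{D,\omega}$ be large, and let $C$, $q_0$, $q_1$ be as in Step 3. By \eqref{eq:small-gap} we have $p_D>p_C$, and $g_{C,\omega}$ has an apex. Place the origin at this apex.

The rest $e$ of $S_D$ goes from $q_1$ to $q_0$, with angles $\theta\in[\theta_0,\theta_1]$ and $\theta_1-\theta_0\leq\pi$. By Step 2, the segments from $q_0$ and $q_1$ to the origin start into the sectors of $D$. Hence
\begin{equation}\label{eq:positive}
q_1\cdot n(\theta_0)>0,\qquad q_0\cdot n(\theta_1)>0 .
\end{equation}
Fix an angle $\theta_*$ interior to an outer edge of $D$. We choose points
\[
y_1=q_1+s_0\tau(\theta_0),\qquad y_2=y_1+s_*\tau(\theta_*)=q_0-s_1\tau(\theta_1),
\]
with $s_0,s_1>0$, $s_*\geq0$ and $s_*\,y_1\cdot n(\theta_*)\geq0$. If $\theta_1-\theta_0<\pi$, we take both points to be the apex of $e$. If $\theta_1-\theta_0=\pi$, we intersect the two parallel tangent lines with a line $\{x\cdot n(\theta_*)=t\}$, for $t$ large. Let $y(\theta)\defeq y_1$ for $\theta<\theta_*$ and $y(\theta)\defeq y_2$ for $\theta>\theta_*$. Then $y$ is constant on each gap contained in $e$.

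Define $X_D$ as follows.
\begin{itemize}
\item On $\omega$ it is the dilation field $X_D(x)=x$.
\item On every other branch of $D$ it equals the value of $y$ on the corresponding gap.
\item On the outer edges of $D$ its normal component is $y\cdot n$, and its tangential component is chosen to make it continuous. On $g_{D,\omega}$ it is any Lipschitz extension.
\item On the rest of the branch at $\omega$ it vanishes, except near $q_0$ and $q_1$ on $S_C$, where it is tangential. This is possible because the vectors $q_0$ and $q_1$ are tangent to $S_C$ at the points $q_0$ and $q_1$.
\end{itemize}
The field $X_D$ lies in the kernel of all terms except $Q_{S_D}$ and $R_\omega$. Thus
\[
Q(X_D)=Q_e(X_D)+Q_\omega(X_D)-Q_{g_{C,\omega}}(X_D).
\]
The last term is zero by \eqref{eq:Q-arc}, since $f=0$ there. By \eqref{eq:Q-path} and \eqref{eq:positive},
\[
Q_e(X_D)=-p_D\bigl(s_0\,q_1\cdot n(\theta_0)+s_*\,y_1\cdot n(\theta_*)+s_1\,q_0\cdot n(\theta_1)\bigr)<0 .
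\]
Finally,
\[
Q_\omega(X_D)=-(p_D-p_C)\int_\omega x\wedge\mathrm dx=-(p_D-p_C)\bigl(q_0\wedge q_1+2a(\omega)\bigr).
\]
Here $a(\omega)>0$, because $\omega$ is a positive Wulff arc. The arc $g_{C,\omega}$ and its apex lie to the left of the line from $q_0$ to $q_1$, so $q_0\wedge q_1>0$. Hence $Q(X_D)<0$.

This proves the first assertion. If $N\geq3$, the negative space contains a nonzero field with $\delta A=0$, and $\E$ is not stable.
\end{proof}

We return to an arbitrary norm. The next two statements will allow us to pass to the limit in Theorem~\ref{thm:selection}.

\begin{proposition}\label{prop:monotone}
For every norm, and all $m,m'$ with $m_i'\geq m_i>0$,
\begin{equation}\label{eq:monotone}
J(m')^2\geq J(m)^2+2|W|\,(m_1'-m_1+m_2'-m_2).
\end{equation}
Consequently $I=J$, and $\M$ is the set of minimizers of \eqref{eq:problem}. Moreover, for all $v\neq0$ and $a\in\R$,
\begin{equation}\label{eq:three-arcs}
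I(m)\leq\ell(v,a+m_1)+\lambda\,\ell(v,a)+\ell(v,a-m_2).
\end{equation}
\end{proposition}

\begin{proof}
The quantities $I$, $J$, $|W|$, $\ell$ depend continuously on the norm. So it suffices to prove \eqref{eq:monotone} and \eqref{eq:three-arcs} for an elliptic norm.

Let $\E\in\M$. By Theorems~\ref{thm:regularity} and~\ref{thm:index} it has two bounded faces. By \eqref{eq:two-faces} and Lemma~\ref{lem:compactness} it is a theta cluster. By \eqref{eq:small-gap}, the outer edge of a face with the lower pressure $p_C$ covers more than half of $\partial B_C$, so its length is at least $|W|/p_C$. Hence $p_1,p_2\geq|W|/J(m)$.

Deforming $\E$ so that only its $i$-th area decreases, by $t$, lowers the perimeter by $p_it+o(t)$. The lower left derivative of $J^2$ with respect to $m_i$ is therefore at least $2|W|$ everywhere. The function $J$ is monotone and $\frac12$-homogeneous, hence continuous, and \eqref{eq:monotone} follows. For any norm, \eqref{eq:monotone} implies that the elements of $\M$ have areas exactly $m$.

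For \eqref{eq:three-arcs}, take optimal curves for the three areas. By Lemma~\ref{lem:dido} they are three different Wulff arcs or segments with the same ends. As $W$ is strictly convex, they have no other common points. They thus bound a theta cluster with areas $m$.
\end{proof}

\begin{lemma}\label{lem:closure}
Let $\E\in\M$ be a limit of theta clusters $\E_k$ with $\per(\E_k)\to\per(\E)$. Then $\E$ is a standard double bubble.
\end{lemma}

\begin{proof}
\emph{Step 1: the limit curves are optimal.} Along a subsequence, the three arcs converge uniformly to curves $\gamma_1,\gamma_0,\gamma_2$ from $q_0$ to $q_1$. The winding numbers of $\gamma_1-\gamma_0$ and $\gamma_0-\gamma_2$ are the characteristic functions of $\E(1)$ and $\E(2)$. With $a\defeq a(\gamma_0)$ we have
\begin{equation}\label{eq:limit}
a(\gamma_1)=a+m_1,\qquad a(\gamma_2)=a-m_2,\qquad L(\gamma_1)+\lambda L(\gamma_0)+L(\gamma_2)\leq I(m).
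\end{equation}
Suppose that $q_0=q_1$. Then \eqref{eq:wulff-curves} bounds the last sum from below by
\[
2\sqrt{|W|}\bigl(\sqrt{|a+m_1|}+\lambda\sqrt{|a|}+\sqrt{|a-m_2|}\bigr).
\]
This function of $a$ is coercive, and it is concave on each interval cut out by $-m_1$, $0$, $m_2$. Its minimum is therefore $J_0(m)>I(m)$, a contradiction. So $v\defeq q_1-q_0\neq0$.

By \eqref{eq:three-arcs}, equality holds in \eqref{eq:limit} and each curve is optimal for its area. Thus $\gamma_0$ is a Wulff arc or a geodesic. Also, for $t>0$,
\[
\ell(v,a+m_1+t)-\ell(v,a+m_1)\geq I(m_1+t,m_2)-I(m)\geq c\min\{t,1\}
\]
by \eqref{eq:three-arcs} and \eqref{eq:monotone}. Lemma~\ref{lem:dido}(2) shows that $\gamma_1$ is a positive arc of a Wulff shape $B_1=z+rW$. Symmetrically, $\gamma_2$ is a negative Wulff arc. Since equality holds in \eqref{eq:net}, no two of the curves share a set of positive length.

\smallskip\noindent\emph{Step 2: the curves meet only at their ends.} By symmetry it suffices to exclude a common point $x\neq q_0,q_1$ of $\gamma_1$ and $\gamma\in\{\gamma_0,\gamma_2\}$. In each case we find a common piece of positive length.

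Suppose that $\gamma$ is a geodesic. Choose $\xi\in W$ with $\xi\wedge v=\|v\|$. Then also $\xi\wedge(x-q_0)=\|x-q_0\|$ and $\xi\wedge(q_1-x)=\|q_1-x\|$. So $z+r\xi$ is a point of $B_1$ farthest to the right of the line from $q_0$ to $x$, and also of the line from $x$ to $q_1$. The point $x$ cuts $\gamma_1$ into two subarcs. If neither were straight, $z+r\xi$ would lie in the relative interior of both. So one of them, say $[q_0,x]$, lies on a side of $B_1$. Then two different points $\xi',\xi''\in W$ realize the norm of $x-q_0$. Between $q_0$ and $x$ the geodesic satisfies $\xi'\wedge\gamma'=\|\gamma'\|=\xi''\wedge\gamma'$, so it coincides with $[q_0,x]$.

Suppose that $\gamma$ is a Wulff arc and that $x$ lies on the line through $q_0,q_1$. Then these three points lie on a side of each of the two Wulff shapes. Both arcs contain the segment from $x$ to the nearer of $q_0,q_1$.

In the remaining case $\gamma$ is an arc of a Wulff shape $B_0$, and $x$ lies in the open half-plane $H$ to the right of the line from $q_0$ to $q_1$. Then $\gamma$ is positive, so $\gamma=\gamma_0$. The winding number of $\gamma_1-\gamma_0$ is nonnegative, which gives $B_0\cap H\subset B_1\cap H$. A supporting line of $B_1$ at $x$ therefore supports $B_0$. If it meets $B_0$ in a segment, the part of that segment near $x$ lies on both arcs. Otherwise it meets each of $B_0,B_1$ only at $x$, and so $B_1$ is the image of $B_0$ under a dilation centred at $x$. If the ratio is $1$, the arcs coincide. If not, $x$, $q_0$ and the image of $q_0$ are three collinear points of $\partial B_1$, whence $[x,q_0]\subset\partial B_1$. Likewise $[x,q_0]\subset\partial B_0$, and the arcs overlap near $x$.
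\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Lemma~\ref{lem:compactness} and Proposition~\ref{prop:monotone}, $\M$ is nonempty and is the set of minimizers of \eqref{eq:problem}. Let $\St\subset\M$ be the set of standard ones. It is closed by Lemma~\ref{lem:closure}.

We show that $\St$ is open in $\M$. Suppose that $\E_k\in\M\setminus\St$ converge to $\E\in\St$. Each $\E_k$ is a limit of reduced clusters with converging perimeters. By Lemma~\ref{lem:closure}, only finitely many of these are theta clusters. A diagonal choice gives reduced clusters $\G_k\to\E$ with $\Fun(\G_k)\to J$, none of which is a theta cluster.

For large $k$, the cluster $\G_k$ has no empty chambers, by Lemma~\ref{lem:reduction}(1). It has at least three bounded faces, by \eqref{eq:two-faces} and $J<J_0(m)$. We may thus assume that $\G_k(1)$ is a disjoint union $F_k\cup F_k'$ with
\[
|F_k|,|F_k'|\geq a_0,\qquad P(F_k)+P(F_k')=P(\G_k(1)).
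\]
The terms of \eqref{eq:perimeter} are lower semicontinuous and their sum converges, so each of them converges. In the limit, $\E(1)$ splits into sets $F,F'$ of positive area with $P(F)+P(F')\leq P(\E(1))$. Then $\Hone(\partial^*F\cap\partial^*F')=0$, and $F$ has no perimeter inside the connected open set $\E(1)$. This is a contradiction.

Hence $\K\defeq\M\setminus\St$ is open, closed, and translation invariant. Suppose it is nonempty, and let $\E_k\to\E\in\K$ be given by Theorem~\ref{thm:selection}. By Theorems~\ref{thm:regularity} and~\ref{thm:index}, each $\E_k$ has exactly two bounded faces. Since $\per(\E_k)\to J<J_0(m)$, \eqref{eq:two-faces} shows that $\E_k$ is a theta cluster for large $k$. Lemma~\ref{lem:closure} then gives $\E\in\St$, a contradiction.

So every minimizer is standard. Its three arcs, together with \eqref{eq:three-arcs}, give \eqref{eq:formula}.
\end{proof}

\section{An application: concavity of the least perimeter}\label{sec:application}

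Hutchings \cite{Hut97} proved that the least perimeter of Euclidean double bubbles is a concave function of the volumes. His argument reflects halves of a minimizer across hyperplanes. For a general norm, the two negative directions of Theorem~\ref{thm:index} can be used instead.

\begin{theorem}\label{thm:concavity}
For every norm and every $\lambda\in(0,2)$, the function $I$ is concave on $(0,\infty)^2$ and strictly increasing in each variable. If the norm is elliptic, then $I$ is strictly concave. In that case, for $m_1\neq m_2$, the wall of every minimizer bulges into the chamber of larger area.
\end{theorem}

\begin{proof}
Monotonicity is contained in Proposition~\ref{prop:monotone}. Concavity passes to limits, so we may assume that the norm is elliptic.

Let $\E$ be a minimizer for $m$, with pressures $p$. By Theorem~\ref{thm:index}, $Q$ is negative definite on a two-dimensional space of fields. By stability, $\delta A$ is injective on this space. So $X\mapsto A(\E_X)$ maps a neighbourhood of $0$ in this space diffeomorphically onto a neighbourhood of $m$. From \eqref{eq:expansion} we obtain $c>0$ such that
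\begin{equation}\label{eq:barrier}
I(m')\leq I(m)+p\cdot(m'-m)-c|m'-m|^2\qquad\text{for $m'$ near $m$}.
\end{equation}
Restrict the continuous function $I$ to a segment and subtract the affine function with the same values at the ends. By \eqref{eq:barrier} the difference has no interior local minimum. It is therefore positive in the interior, which is strict concavity.

By \eqref{eq:barrier}, $p$ is a supergradient of $I$ at $m$. Since $I(m_2,m_1)=I(m_1,m_2)$, strict concavity gives $(p_1-p_2)(m_2-m_1)>0$ when $m_1\neq m_2$. The smaller chamber thus has the higher pressure, and the last claim follows from \eqref{eq:equilibrium}.
\end{proof}

\appendix
\section{Shortest arcs with given endpoints and area}

The first part of the following lemma is classical, see \cite{Bus47,Ber94}. We include its proof because the second part relies on it.

\begin{lemma}\label{lem:dido}
Let $\|\cdot\|$ be any norm, $v\neq0$, and $a\in\R$.
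\begin{enumerate}
\item The value $\ell(v,a)$ is attained, and every optimal curve is a Wulff arc or a geodesic.
\item If $\ell(v,a+t)\geq\ell(v,a)+c\min\{t,1\}$ for some $c>0$ and all $t>0$, then every optimal curve is a positive Wulff arc.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $H$ be the half-plane to the right of the line from $0$ to $v$. If $B$ is a Wulff shape with $0,v\in\partial B$, its positive arc from $0$ to $v$ has signed area $|B\cap H|$. Take any other curve with these ends and this area, and close it with the rest of $\partial B$. By \eqref{eq:wulff-curves}, the arc of $\partial B$ is optimal, and every optimal curve for this area is a positive Wulff arc.

We determine which areas arise in this way. For $0<h<h_0$, let $w(h)$ be the Euclidean length of the chord of $W$ parallel to $v$, at distance $h$ from the right supporting line. Here $h_0$ is the width of $W$ in the direction orthogonal to $v$. Mapping this chord onto $[0,v]$ gives a Wulff shape of radius $r(h)=|v|/w(h)$, whose positive arc has an area $\alpha(h)$ depending continuously on $h$.

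As $h\to h_0$, either $w(h)\to0$ and $\alpha(h)\to\infty$, or the chords converge to a side of $W$. In the second case we continue the family with shrinking subsegments of that side, and the area again tends to infinity.

As $h\to0$, if $w$ has a positive limit then $\alpha\to0$, and we set $a_*\defeq0$. Otherwise $r(h)\to\infty$, while $\alpha(h)\leq|v|^2h/w(h)$ stays bounded, because $w$ is concave. Let $a_*$ be a limit point of $\alpha(h)$. On a positive arc of $z+rW$ from $0$ to $v$ we have $\|\gamma'\|=r^{-1}(\gamma-z)\wedge\gamma'$. Its length is thus
\[
\frac{2\alpha}{r}-\frac zr\wedge v\leq\frac{2\alpha}{r}+\|v\|.
\]
So a subsequence of these arcs converges to a geodesic with area $a_*$. Its convex combinations with the segment are geodesics, and they realize all areas in $[0,a_*]$.

In both cases, every $a>a_*$ is the area of a positive Wulff arc, and $\ell(v,a)=\|v\|$ for $0\leq a\leq a_*$. Negative areas are obtained by the point reflection through $v/2$. This proves (1).

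Under the assumption of (2) we must have $a\geq a_*$, since $\ell(v,a_*)=\|v\|\leq\ell(v,a)$. For $0<t<1$, let $B_t$ be a Wulff shape, of radius $r_t$, whose positive arc has area $a+t$. Close an optimal curve for $a$ with the rest of $\partial B_t$. By \eqref{eq:wulff-curves},
\[
ct\leq\ell(v,a+t)-\ell(v,a)\leq2\sqrt{|W|}\Bigl(\sqrt{|B_t|}-\sqrt{|B_t|-t}\Bigr)\leq\frac{2t}{r_t}.
\]
Thus $r_t\leq2/c$. As $t\to0$, a subsequence of $B_t$ converges to a Wulff shape $B$ with $0,v\in\partial B$ and $|B\cap H|=a$. The first paragraph now applies.
\end{proof}

\end{document}
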